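\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\kg}{\mathfrak g}
\newcommand{\kB}{\mathfrak B}
\newcommand{\kj}{\mathfrak j}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\renewcommand{\S}{\mathbb S}
\renewcommand{\d}{\mathrm d}
\renewcommand{\Re}{\mathrm{Re}}
\newcommand{\del}{\partial}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
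\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\sH}{\mathscr H}
\newcommand{\bN}{\mathbf N}
\newcommand{\br}{\mathbf r}
\newcommand{\fin}{\mathrm{fin}}

\title{A Peter--Weyl theorem for loop groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an $L^2$ Peter--Weyl theorem for the loop group of a compact, simple, simply connected Lie group, at every integer level above the dual Coxeter number. The matrix coefficients of the positive energy representations span a dense subspace of the $L^2$-space of a two-sided Kac--Moody unitarising measure, which is therefore the Hilbert space of the Wess--Zumino--Witten model. We also construct the imaginary non-Abelian multiplicative chaos on this probability space.

The main tool is a criterion for positive energy in terms of a number operator. The criterion applies because the one-point function of the real chaos in the adjoint representation is integrable over the disc.
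\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview and main results}
The Peter--Weyl theorem identifies the $L^2$-space of a compact group with the sum of the spaces $\bar V\otimes V$ over its irreducible representations. The canonical quantisation of the Wess--Zumino--Witten (WZW) model rests on the same statement for a loop group: the square integrable sections of the level $k$ line bundle should decompose in this way over the positive energy representations \cite{GW86,FGK88}. Loop groups have no Haar measure, so one first needs a substitute. Pickrell constructed one at level zero on a space of generalised loops \cite{Pic00}, and he singles out an analytic Peter--Weyl theorem at positive level as an important problem \cite{Pic22}. Baverez introduced one-sided unitarising measures $\nu_\kappa$ at positive level \cite{Bav26a} and built a non-Abelian multiplicative chaos from them \cite{Bav26b}.

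In this paper we prove the decomposition. Let $G$ be a compact, simple, simply connected Lie group with dual Coxeter number $\check h$, and let $LG$ be its group of polynomial loops. Let $(\cH_\lambda)_{\lambda\in P_k}$ be the finitely many irreducible positive energy representations at level $k$ of the central extension $\widehat{LG}$, and let $v\in\cH_0$ be the vacuum. A \emph{formal loop} is a product $\gamma=g_-g_0g_+$, where $g_0\in G_\C$ and $g_\pm$ is a $G_\C$-valued power series in $z^{\pm1}$ with constant term $1$. Two vectors $x,y\in\cH_\lambda$ of finite energy define a function on the space $\cX$ of formal loops, the matrix coefficient
\[\psi_{x,y}(\gamma):=\langle g_-g_0g_+y,x\rangle.\]
For $\chi=(\chi_1,\chi_2)\in\widehat{LG}\times\widehat{LG}$, we set
\begin{equation}\label{eq:Pi}
\gamma\cdot\chi:=\chi_1^{-1}\gamma\chi_2,\qquad\sigma_\chi:=\psi_{\chi_1v,\chi_2v},\qquad\Pi(\chi)F(\gamma):=\sigma_\chi(\gamma)F(\gamma\cdot\chi).
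\end{equation}
This is the action on sections of the level $k$ line bundle, trivialised by the vacuum matrix coefficient. A probability measure $\mu$ on $\cX$ is \emph{unitarising at level $k$} if $\Pi$ is unitary on $L^2(\mu)$. It is \emph{ergodic} if every measurable function which is a.s.\ invariant under each map $\gamma\mapsto\gamma\cdot\chi$ is a.s.\ constant. Details are given in Section \ref{sec:prelim}.

\begin{theorem}\label{thm:PW}
Let $k>\check h$ be an integer. There exists an ergodic unitarising measure at level $k$. For every such measure $\mu$, there are constants $c_\lambda>0$ such that the maps $\bar x\otimes y\mapsto c_\lambda^{-1/2}\psi_{x,y}$ extend to a unitary equivalence of representations of $\widehat{LG}\times\widehat{LG}$,
\[\bigoplus_{\lambda\in P_k}\bar\cH_\lambda\otimes\cH_\lambda\simeq L^2(\mu).\]
\end{theorem}

The main assertion is surjectivity. The right-hand side consists of \emph{all} square integrable functions, whereas the $\psi_{x,y}$ are holomorphic. Their span is not stable under products or complex conjugation, so the Stone--Weierstrass argument is not available. Indeed, the statement is false for Pickrell's measure at level zero, where the left-hand side is one dimensional. It follows from the theorem that the Sugawara Hamiltonian is self-adjoint on $L^2(\mu)$ with discrete spectrum, and that the character of $L^2(\mu)$ is the torus partition function of the WZW model.

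The proof has two parts: we show that $L^2(\mu)$ has positive energy, and we determine its highest weight vectors. The first part comes from the following general criterion, in which the $J_{b,m}$ are the modes of the currents in an orthonormal basis $\kB$ (smooth domains are defined in Section \ref{subsec:lie}).

\begin{theorem}\label{thm:Fock}
Let $k\geq1$. Suppose that a unitary representation of $\widehat{LG}$ at level $k$ has a smooth domain $\cC$ such that
\begin{equation}\label{eq:number}
\sum_{b\in\kB,m\geq1}\frac1m\|J_{b,m}F\|^2<\infty\qquad\text{for all }F\in\cC.
\end{equation}
Then it is a direct sum of copies of the $\cH_\lambda$.
\end{theorem}

Finally, we construct the imaginary chaos proposed in \cite[Section 1.2]{Bav26b}. Let $(\varrho_\lambda,V_\lambda)$ be the representation of $G_\C$ with highest weight $\lambda$, let $\Omega_\lambda$ be its Casimir eigenvalue, and put $\Delta_\lambda:=\frac{\Omega_\lambda}{2(k+\check h)}$.

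\begin{theorem}\label{thm:chaos}
Let $\mu$ be unitarising at level $k\geq1$, and let $\lambda\in P_k$. The $\mathrm{End}(V_\lambda)$-valued fields
\[\Phi^\epsilon_\lambda(e^{i\theta}):=(1-e^{-2\epsilon})^{-2\Delta_\lambda}\varrho_\lambda\left(g_-(e^{\epsilon+i\theta})g_0g_+(e^{-\epsilon+i\theta})\right)\]
converge in $L^2(\mu;H^{-1}(\S^1))$ as $\epsilon\to0$ if and only if $4\Delta_\lambda<1$. In an orthonormal basis of $V_\lambda$, the entries of the limit $\Phi_\lambda$ are orthogonal, and each has two-point function $c_\lambda|z-z'|^{-4\Delta_\lambda}$ with $c_\lambda>0$. For every $\chi$, we have $\Phi_\lambda(\gamma\cdot\chi)=\varrho_\lambda(\chi_1)^{-1}\Phi_\lambda(\gamma)\varrho_\lambda(\chi_2)$ almost surely.
\end{theorem}

\subsection{Discussion}
There is an algebraic Peter--Weyl theorem for regular functions on Kac--Moody groups \cite{KP83}, and a topological one in twisted $K$-theory \cite{FHT11}. We know of no earlier $L^2$ version for a non-Abelian $G$ at any level.

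The framework of formal loops is Pickrell's. Three auxiliary statements that we need are among his conjectures \cite{Pic22}: the existence of the measure at positive level, the independence of its root subgroup coordinates, and a consequence of his formula for the diagonal distribution. Proofs are included in Sections \ref{subsec:existence} and \ref{subsec:roots}. The coordinates come from \cite{Lu99,PP10}, and the idea of taking limits of asymptotically invariant measures from \cite{MM92,Pic00}.

For the Heisenberg algebra, Theorem \ref{thm:Fock} is the classical characterisation of Fock representations by the existence of a number operator \cite{DDR66,Cha67}. There the different modes commute. We replace this by a Bochner inequality for a family of metrics which interpolates between the K\"ahler and the bi-invariant metric. For the K\"ahler metric and positive energy representations, an identity of this type was used by Teleman \cite{Tel95}.

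The link with \cite{Bav26a,Bav26b} is through $\kappa=-2\check h-k$: the law of $g_+$ satisfies, for polynomial loops, the one-sided covariance formula which defines $\nu_\kappa$. We use no result of these two papers, but the exponent of the real chaos found in \cite{Bav26b} governs our range of levels. For the Hermitian Yang--Mills metric $H=(g_0g_+)^*g_0g_+$, the mean of $\varrho_\lambda(H(z))$ is proportional to $(1-|z|^2)^{-2\Delta_\lambda}$. Condition \eqref{eq:number} follows from the integrability of this function over $\D$ in the adjoint representation, which holds exactly when $k>\check h$. We expect Theorem \ref{thm:PW} to fail for $1\leq k\leq\check h$, but we do not prove it.

Under Theorem \ref{thm:PW}, the smeared fields $\Phi_\lambda$ are commuting normal operators on the WZW Hilbert space. They have the transformation rule of the primary fields, and the same action on the vacuum by \eqref{eq:vertex}. Their higher moments should be the WZW correlation functions on the circle; we do not compute them here.

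\section{Preliminaries}\label{sec:prelim}

\subsection{Lie groups and loop groups}\label{subsec:lie}
The facts in this subsection and the next are standard \cite{Kac90,Kum02,PS86,Pic22}. We view $G$ as a group of unitary matrices. The invariant form $\tr$ on $\kg_\C$ gives squared length $2$ to the highest root $\vartheta$, and $\kB\subset i\kg$ is an orthonormal basis, so that $\Omega_\vartheta=2\check h$. We fix a maximal torus $T$ and opposite maximal unipotent subgroups $N,\bar N$. We write $Q_+$ for the monoid generated by the positive roots and $\rho$ for half their sum. Inner products are linear in the first variable.

At level $k$, the operators $J_{b,m}=J(bz^m)$ satisfy
\begin{equation}\label{eq:KM}
[J_{b,m},J_{c,n}]=J_{[b,c],m+n}+km\,\tr(bc)\delta_{m+n,0},\qquad J_{b,m}^*=J_{b^*,-m}.
\end{equation}
The set $P_k$ consists of the dominant weights with $\lambda(\vartheta^\vee)\leq k$. The space $\cH_\lambda^\fin$ of finite energy vectors has lowest energy subspace $V_\lambda$, and it is spanned by the $\widehat{LG}$-orbit of any of its non-zero vectors.

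A real affine root $\beta=\alpha+m\delta$ defines an $\mathfrak{sl}_2$-triple $(e_\beta,\beta^\vee,f_\beta)$, with $e_\beta=e_\alpha z^m$ and $f_\beta=e_\beta^*$, and a subgroup $K_\beta\simeq\mathrm{SU}_2$ of $LG$. The $K_\beta$ with $\beta$ simple generate $LG$. We call $X=ez^n-e^*z^{-n}$ \emph{elementary} if $n\geq1$ and $e\in\Ad_G(\C e_\vartheta)$. Then $e^{tX}\in LG$ has degree bounded in $t\in\R$. Such elements $e$ span $\kg_\C$.

A \emph{smooth domain} for a unitary representation $\Pi$ of $\widehat{LG}$ is a dense invariant subspace $\cC$ with operators $J_{b,m}:\cC\to\cC$ which satisfy \eqref{eq:KM}, transform under $\Pi$ by the adjoint action, and obey $\frac{\d}{\d t}|_{t=0}\Pi(e^{tX})F=J(X)F$ for $F\in\cC$ and $X$ constant or elementary.

\subsection{Formal loops}
The space $\cX$ is Polish. Its coordinates are $g_0$ and the coefficients $\omega_m^\pm$ of
\[g_+^{-1}\del_zg_+=\sum_{m\geq1}\omega_m^+z^{m-1},\qquad(\del_wg_-)g_-^{-1}=\sum_{m\geq1}\omega^-_mw^{m-1},\quad w=1/z.\]
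It is the big cell of $G_\C(\C((z^{-1})))\times_{G_\C(\C[z,z^{-1}])}G_\C(\C((z)))$, on which polynomial loops act from both sides. Each $\psi_{x,y}$ is a polynomial in finitely many coordinates. For $k\geq1$, we have $\gamma\cdot\chi\in\cX$ if and only if $\sigma_\chi(\gamma)\neq0$, and then
\begin{equation}\label{eq:cov}
\psi_{\chi_1x,\chi_2y}(\gamma)=\sigma_\chi(\gamma)\psi_{x,y}(\gamma\cdot\chi).
\end{equation}
Expressions such as $\sigma_\chi(\gamma)F(\gamma\cdot\chi)$ are set to zero where $\sigma_\chi$ vanishes. For $b,c\in\kB$, \eqref{eq:KM} gives
\begin{equation}\label{eq:coords}
\begin{gathered}
\psi_{v,J_{b,-m}v}=k\,\tr(b\omega^+_m),\qquad\psi_{J_{b,-m}v,v}=k\,\tr(b\omega_m^-),\\
\psi_{J_{b,-1}v,J_{c,-1}v}=k\,\tr(b\,\Ad_{g_0}c)+k^2\tr(b\omega_1^-)\tr(c\omega_1^+).
\end{gathered}
\end{equation}
For $x\in V_\lambda$, put $x(z):=e^{zL_{-1}}x$, where $L_{-1}$ is the Sugawara operator. Then $J_{b,m}x(z)=z^m(bx)(z)$ for $m\geq0$, and $\langle y(z),x(w)\rangle=(1-z\bar w)^{-2\Delta_\lambda}\langle y,x\rangle$. Hence, as power series in $z$ and $\bar w$,
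\begin{equation}\label{eq:vertex}
\psi_{x(w),y(z)}=(1-z\bar w)^{-2\Delta_\lambda}\langle\varrho_\lambda(g_-(1/\bar w)g_0g_+(z))y,x\rangle,\qquad x,y\in V_\lambda.
\end{equation}

\subsection{Unitarising measures}
Explicitly, $\mu$ is unitarising if for all $\chi$ and all Borel $F\geq0$,
\begin{equation}\label{eq:unitarising}
\int F(\gamma\cdot\chi)|\sigma_\chi(\gamma)|^2\d\mu(\gamma)=\int F\d\mu.
\end{equation}
The involution $\gamma\mapsto\gamma^*=g_+^*g_0^*g_-^*$ exchanges the left and right actions and preserves the set of unitarising measures.

\begin{lemma}\label{lem:Schur}
Let $\mu$ be unitarising. If $\psi_{x,y}\in L^2(\mu)$ for one pair of non-zero vectors of $\cH_\lambda^\fin$, then this holds for all pairs, and
\[\langle\psi_{x,y},\psi_{x',y'}\rangle=c_\lambda\langle y,y'\rangle\langle x',x\rangle\]
for some $c_\lambda>0$. Different weights $\lambda$ give orthogonal spaces.
\end{lemma}
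\begin{proof}
By \eqref{eq:cov}, the translates of $\psi_{x,y}$ span all the matrix coefficients of $\cH_\lambda$. An invariant sesquilinear pairing between irreducible highest weight modules is unique up to a scalar, and vanishes if they are inequivalent. Finally, $c_\lambda\neq0$ since $\varrho_\lambda(g_0)\neq0$.
\end{proof}

The lemma applies to $\lambda=0$, as $\psi_{v,v}=1$. By \eqref{eq:coords}, $\int|\omega_m^\pm|^2\d\mu=m\dim\kg/k$. Thus $g_+$ and $g_-$ a.s.\ converge in $\{|z|<1\}$ and $\{|z|>1\}$ respectively.

\section{Proof of Theorem \ref{thm:Fock}}\label{sec:Fock}

Let $\sH$ be the representation space. The whole section remains valid with $G\times G$ in place of $G$, both factors being at level $k$, and we will use it in this form.

\subsection{Some quadratic forms}
Put $\nabla_mF:=\sum_{b\in\kB}b\otimes J_{b,m}F$. Let $\cQ$ be the completion of $\cC$ for the norm
\[\|F\|_\cQ^2:=\|F\|^2+\sum_{m\geq0}\frac{\|\nabla_mF\|^2}{1+m}.\]
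It embeds in $\sH$ because the $J_{b,m}$ are closable. For $b,c\in\kB$ and $F,F'\in\cC$,
\begin{equation}\label{eq:ibp}
\langle J_{b,-m}F,J_{c,-n}F'\rangle=\langle J_{c,n}F,J_{b,m}F'\rangle+\langle F,[J_{b,m},J_{c,-n}]F'\rangle.
\end{equation}
In particular, every $J_{b,m}$, $m\in\Z$, is bounded from $\cQ$ to $\sH$. Thus \eqref{eq:ibp} extends to $\cQ$, with the bracket read from \eqref{eq:KM}.

For $\tau\geq0$, we set
\[w_m:=\frac1{1+\tau m},\qquad\cE_\tau(F):=\sum_{m\geq1}w_m\|\nabla_mF\|^2,\]
and $q_\tau(F):=\|F\|^2+\frac12\|\nabla_0F\|^2+\cE_\tau(F)$. For $\tau>0$, the form $q_\tau$ is equivalent to $\|\cdot\|_\cQ^2$. These forms are $G$-invariant. On the $G$-isotypic component $\sH^\lambda$ of type $V_\lambda$, we have $\|\nabla_0F\|^2=\Omega_\lambda\|F\|^2$. Hence $\cE_\tau$ is closed on $\cQ\cap\sH^\lambda$ and defines a self-adjoint operator $E_\tau\geq0$ on $\sH^\lambda$. Our goal is to show that the Sugawara form $\cE_0$ is densely defined, although it may be infinite on $\cC$.

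\begin{lemma}\label{lem:reg}
If $\tau>0$ and $F\in\sH^\lambda$ is in the domain of $E_\tau$, then $J_{b,n}F\in\cQ$ for all $b\in\kB$ and $n\neq0$.
\end{lemma}
\begin{proof}
Let $X$ be elementary and $U_t=\Pi(e^{tX})$. The operator $U_{-t}J_{b,m}U_t-J_{b,m}$ is a combination, with coefficients $O(t)$, of the $J_{c,m'}$ with $|m'-m|$ bounded, and of the identity when $m$ is bounded. So $U_t$ preserves $\cQ$, and
\[|q_\tau(U_tF,U_tF')-q_\tau(F,F')|\leq C|t|\|F\|_\cQ\|F'\|_\cQ,\qquad|t|\leq1.\]
Our assumption on $F$ gives $|q_\tau(F,\cdot)|\leq C\|\cdot\|$. Therefore, for $F'\in\cQ$,
\[|q_\tau(U_tF-F,F')|\leq C\|U_{-t}F'-F'\|+C|t|\|F'\|_\cQ\leq C'|t|\|F'\|_\cQ.\]
The quotients $(U_tF-F)/t$ are thus bounded in $\cQ$, and their limit $J(X)F$ is in $\cQ$. Each $J_{b,n}$ is a linear combination of such operators $J(X)$.
\end{proof}

By testing against $\cC$, we see that the relations \eqref{eq:KM} hold on these vectors $F$.

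\subsection{A Bochner inequality}
\begin{proposition}\label{prop:Bochner}
There is a constant $C_\lambda$ such that, for all $\tau>0$ and all $F\in\sH^\lambda$ in the domain of $E_\tau$,
\[k\sum_{m\geq1}mw_m^2\|\nabla_mF\|^2\leq\|E_\tau F\|^2+C_\lambda\cE_\tau(F).\]
\end{proposition}
\begin{proof}
For $m,n\geq1$, Lemma \ref{lem:reg} allows us to define $\bN_mF:=\sum_bJ_{b,-m}J_{b,m}F$ and
\[\Theta^\pm_{m,n}:=\frac12\sum_{b,c\in\kB}b\otimes c\otimes(J_{b,m}J_{c,n}\pm J_{c,n}J_{b,m})F.\]
Note that $\|\Theta^-_{m,n}\|^2=\frac{\check h}2\|\nabla_{m+n}F\|^2$. We apply \eqref{eq:ibp} to the vectors $J_{b,m}F$ and $J_{c,n}F$, and use that $\tr(a[b,c])$ is imaginary and antisymmetric in $a,b,c\in\kB$. For $m>n$, this gives
\begin{equation}\label{eq:offdiag}
\begin{aligned}
\Re\langle\bN_mF,\bN_nF\rangle={}&\|\Theta^+_{m,n}\|^2-\|\Theta^-_{m,n}\|^2\\
&+2\Re\langle\Theta^-_{m-n,n},\Theta^+_{m-n,n}+\Theta^-_{m-n,n}\rangle.
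\end{aligned}
\end{equation}
For $m=n$, the bracket consists of the central term and of a zero mode. The zero modes are bounded on the finitely many isotypic components occurring in $\kg_\C\otimes V_\lambda$, so
\begin{equation}\label{eq:diag}
\|\bN_mF\|^2\geq\|\Theta^+_{m,m}\|^2-\|\Theta^-_{m,m}\|^2+(km-C_\lambda)\|\nabla_mF\|^2.
\end{equation}

For $F'\in\cC$, we have $\langle E_\tau F,J_{c,-n}F'\rangle=\sum_mw_m\langle\bN_mF,J_{c,-n}F'\rangle$. After applying \eqref{eq:ibp} to each term, the series is absolutely convergent and continuous in $F'\in\cQ$, because $F$ and $J_{c,n}F$ are in $\cQ$. We may thus take $F'=J_{c,n}F$, which yields $\langle E_\tau F,\bN_nF\rangle=\sum_mw_m\langle\bN_mF,\bN_nF\rangle$. Expanding $\|E_\tau F-\sum_{n\leq M}w_n\bN_nF\|^2\geq0$, we get
\[\|E_\tau F\|^2\geq\sum_{m,n\geq1}B_{m,n}\Re\langle\bN_mF,\bN_nF\rangle,\qquad B_{m,n}:=w_mw_n\mathbf 1_{\min(m,n)\leq M}.\]
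We insert \eqref{eq:offdiag} and \eqref{eq:diag}, and use that $\langle\Theta^-_{m,n},\Theta^+_{m,n}\rangle$ is antisymmetric in $(m,n)$. The result is
\[\|E_\tau F\|^2\geq\sum_{m\leq M}(km-C_\lambda)w_m^2\|\nabla_mF\|^2+\sum_{m,n\geq1}I_{m,n},\]
where, with $p=B_{m,n}$, $q=B_{m+n,n}$, $r=B_{m+n,m}$ and $\Theta^\pm=\Theta^\pm_{m,n}$,
\[I_{m,n}:=p\|\Theta^+\|^2+2(q-r)\Re\langle\Theta^-,\Theta^+\rangle+(2q+2r-p)\|\Theta^-\|^2.\]
If $m,n>M$, then $I_{m,n}=0$. Otherwise, completing the square gives $I_{m,n}\geq h_{m,n}\|\Theta^-\|^2$, with $h_{m,n}:=2q+2r-p-(q-r)^2/p$.

If $m,n\leq M$, put $x=1+\tau m$ and $y=1+\tau n$, so that $w_{m+n}=1/(x+y-1)$. Then
\[h_{m,n}=\frac{4xy-1}{xy(x+y-1)^2}>0.\]
If $n\leq M<m$, then $r=0$ and
\[h_{m,n}=-\frac{(p-q)^2}p=-\tau^2n^2w_nw_mw_{m+n}^2\geq-w_{m+n}^2.\]
The remaining case is symmetric. Each value $j>M$ of $m+n$ arises from at most $2M$ pairs of the last two types, and $Mw_j\leq1/\tau$. Hence
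\[\sum_{m,n}I_{m,n}\geq-\frac{\check h}\tau\sum_{j>M}w_j\|\nabla_jF\|^2,\]
and we conclude by letting $M\to\infty$.
\end{proof}

\subsection{Completing the proof}
The next statement implies Theorem \ref{thm:Fock}, since the unitary highest weight modules are the $\cH_\lambda^\fin$ and the groups $K_\beta$ act on them by exponentiation.

\begin{proposition}\label{prop:hw}
The $G$-finite vectors $\Psi\in\cQ$ with $\nabla_m\Psi=0$ for all $m\geq1$ generate a dense subspace of $\sH$ under the operators $J_{b,n}$.
\end{proposition}
\begin{proof}
\textbf{The form $\cE_0$ is densely defined.} Fix a unit vector $F\in\cQ\cap\sH^\lambda$ and $s>C_\lambda$, and put $F_\tau:=(s+E_\tau)^{-1}F$. Since $\del_\tau w_m=-mw_m^2$, Proposition \ref{prop:Bochner} gives, for $\tau>0$,
\begin{equation}\label{eq:Riccati}
\del_\tau\langle F_\tau,F\rangle=\sum_mmw_m^2\|\nabla_mF_\tau\|^2\leq\frac1k\|(s+E_\tau)F_\tau\|^2=\frac1k.
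\end{equation}
As $\tau\downarrow0$, the closed forms $\cE_\tau$ increase to $\cE_0$, with domain $\cQ_0:=\{F'\in\cQ\cap\sH^\lambda|\,\cE_0(F')<\infty\}$. By the monotone convergence theorem for forms \cite{Sim78}, $\cE_0$ is closed, and the resolvents converge strongly to its resolvent on the closure $\bar\cQ_0$, extended by zero on the orthogonal complement. Let $P$ be the projection onto $\bar\cQ_0$. By \eqref{eq:Riccati} and Jensen's inequality,
\[\|PF\|^2\geq s\langle F_0,F\rangle\geq s\langle F_\tau,F\rangle-\frac{s\tau}k\geq\frac1{1+\cE_\tau(F)/s}-\frac{s\tau}k.\]
By dominated convergence, $\tau\cE_\tau(F)\to0$ as $\tau\to0$. Taking $s=\epsilon/\tau$ and letting first $\tau$ and then $\epsilon$ tend to zero, we find $PF=F$. Thus $\cE_0$ defines a self-adjoint operator $E_0$ on $\sH^\lambda$.

\smallskip
\textbf{The currents shift the energy.} Let $S_\tau$ be the direct sum over $\lambda$ of the operators $E_\tau+\frac12\Omega_\lambda$. Fix $n\geq1$ and $c\in\kB$, and write $J=J_{c,n}$ and $Y_m=\sum_bJ_{[b,c],n-m}J_{b,m}$. From \eqref{eq:KM}, for $m\geq0$,
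\[[\bN_m,J]=Y_m-Y_{m+n}-kn\delta_{m,n}J,\qquad Y_m+Y_{n-m}=-2\check hJ.\]
Summation by parts then gives, as forms,
\begin{align*}
[S_\tau,J]={}&-n(k+\check h)J+kn(1-w_n)J\\
&+\sum_{m=1}^n(w_m-1)Y_m+\sum_{m>n}(w_m-w_{m-n})Y_m.
\end{align*}
By Lemma \ref{lem:reg}, this is valid between $G$-finite vectors $F,F'$ in the domain of $S_\tau$, for $\tau>0$. For $m>n$, we have $|w_m-w_{m-n}|=n\tau w_mw_{m-n}$ and $|\langle Y_mF,F'\rangle|\leq C\|\nabla_mF\|\|\nabla_{m-n}F'\|$. So, for $\tau\leq1$,
\begin{equation}\label{eq:Sugawara}
\left|\langle JF,S_\tau F'\rangle-\langle S_\tau F,J^*F'\rangle+n(k+\check h)\langle JF,F'\rangle\right|\leq C_n\tau\sqrt{q_\tau(F)q_\tau(F')}.
\end{equation}
Take for $F,F'$ the images of two fixed $G$-finite vectors by $(1+S_\tau)^{-1}$. As $\tau\to0$, the vectors $F,F',S_\tau F,S_\tau F'$ converge strongly, $q_\tau(F)$ and $q_\tau(F')$ stay bounded, and hence $JF$ and $J^*F'$ converge weakly. Thus the left-hand side of \eqref{eq:Sugawara} vanishes at $\tau=0$.

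Put $L_0:=S_0/(k+\check h)$, and let $\mathscr F$ be the union of its spectral subspaces for bounded intervals. This is a dense space of $G$-finite vectors of $\cQ$. We have shown that $L_0J_{c,n}=J_{c,n}(L_0-n)$ on $\mathscr F$, for $n$ of either sign. As $J_{c,n}$ is bounded on each of these spectral subspaces, it shifts the spectrum by $-n$ and preserves $\mathscr F$.

The vectors $\Psi$ of the statement are finite sums of eigenvectors of $L_0$. Let $\sH'$ be the orthogonal complement of the space that they generate. It reduces $L_0$, and the currents preserve $\mathscr F\cap\sH'$. If $\sH'\neq0$, pick a non-zero vector of $\sH'$ with spectrum within $1/2$ of the bottom of the spectrum on $\sH'$. It is killed by $\nabla_m$ for all $m\geq1$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:PW}}

The level $k\geq1$ is arbitrary until Section \ref{subsec:test}.

\subsection{Existence of the measure}\label{subsec:existence}
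\begin{proposition}\label{prop:existence}
There exists an ergodic unitarising measure at level $k$.
\end{proposition}
\begin{proof}
We first build measures which satisfy \eqref{eq:unitarising} up to a bounded defect, and then remove the defect by zooming in at a point of the circle.

\smallskip
\textbf{Approximating measures.} For a $C^1$ loop $\gamma$ in $G$, let $\mathsf h_\gamma$ be the block of the multiplication operator $\Ad_\gamma$ on $L^2(\S^1;\kg_\C)$ which maps non-negative modes to negative ones. Put
\[W(\gamma):=\det(1-\mathsf h_\gamma^*\mathsf h_\gamma)^{k/2\check h}\in[0,1].\]
For smooth loops, $W(\gamma)=|\langle\gamma v,v\rangle|^2$, as one sees in the fermionic Fock representation, which has level $2\check h$ \cite[Chapter 10]{PS86}. By continuity, $W$ is invariant under M\"obius reparametrisations on all $C^1$ loops. If $W(\gamma)>0$, the Birkhoff factorisation makes $\gamma$ a point of $\cX$, and $W(\gamma\cdot\chi)=|\sigma_\chi(\gamma)|^2W(\gamma)$ for polynomial $\chi$.

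Let $R\geq1$. Under $\mathbb Q_R$, let $A:\R/2\pi\Z\to\kg\oplus\kg$ be the continuous centred Gaussian process with action $\frac1{2R}\int|A|^2+\frac1{2R^3}\int|A'|^2$. Let $p$ solve $p^{-1}p'=A$, with $p(0)$ independent and Haar distributed in $G\times G$. Write $p(2\pi)p(0)^{-1}=e^{2\pi Y}$, using a bounded measurable logarithm. Then $(\gamma_1,\gamma_2):=e^{-\theta Y}p(\theta)$ is a pair of i.i.d.\ loops, and we set $\gamma:=\gamma_1^{-1}\gamma_2$.

A smooth loop $\chi$ in $G\times G$ acts by $p\mapsto p\chi$. This sends $\gamma$ to $\gamma\cdot\chi$ and $A$ to $\Ad_{\chi^{-1}}(A+\chi'\chi^{-1})$. The Radon--Nikodym derivative is given by the variation of the action:
\begin{equation}\label{eq:Girsanov}
\E_{\mathbb Q_R}\big[F(p\chi)e^{-\kj(\chi'\chi^{-1})+O(\varepsilon)}\big]=\E_{\mathbb Q_R}[F(p)],
\end{equation}
where the implied constant depends only on $\chi$, and
\[\kj(B):=\frac1R\int\langle A,B\rangle\d\theta-\frac1{R^3}\int\langle[B,A],\d A\rangle,\qquad\varepsilon:=\frac1R+\frac{\|A\|_{L^2}^2}{R^3}.\]
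To obtain this Girsanov formula, sample $A$ at dyadic points, where the transformation preserves Lebesgue measure, and note that the likelihood ratios of $\chi$ and $\chi^{-1}$ have positive limits. Direct substitution also shows that $p\mapsto p\chi$ changes $\kj(B)$ into $\kj(\Ad_\chi B)+O(\varepsilon)$, for fixed smooth $B$. Let $\mathbb P_R$ be the probability measure proportional to $W(\gamma)\mathbb Q_R$.

\smallskip
\textbf{The defect is bounded.} With $\mathbb Q_R$-probability at least $1/2$, we have $\|\gamma_1'\|_{L^2}\leq CR$. A ball of radius $R$ in $H^1(\S^1)$ can be covered by $e^{O(R)}$ balls of any fixed radius for the uniform norm \cite{BS67}. So $\gamma_1$ and $\gamma_2$ obey this bound and fall in the same small ball with probability at least $e^{-O(R)}$. On this event, $\|\mathsf h_\gamma\|\leq1/2$ and $\|\mathsf h_\gamma\|^2_{\mathrm{HS}}\leq C\|\gamma'\|_{L^2}=O(R)$, so $W(\gamma)\geq e^{-O(R)}$. Therefore $\mathbb P_R\leq e^{C_0R}\mathbb Q_R$.

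In terms of the white noise generating $A$, the variable $R\kj(B)/\|B\|_\infty$ is the sum of a linear form of variance $O(R)$ and a centred quadratic form of operator norm $O(1)$ and squared Hilbert--Schmidt norm $O(R)$. Also, $\|A\|_{L^2}^2/R$ is a positive quadratic form of norm $O(1)$ and trace $O(R)$. By Chernoff's bound, there is $C_1$, independent of $B$, such that the events $\{|\kj(B)|>C_1\|B\|_\infty\}$ and $\{\varepsilon>C_1/R\}$ have $\mathbb Q_R$-probability at most $e^{-2C_0R}$. Hence their $\mathbb P_R$-probabilities tend to zero. Along a subsequence $R\to\infty$, the finite dimensional laws of $\kj$ under $\mathbb P_R$ converge to those of a random $\kg\oplus\kg$-valued measure $\kj_\infty$ of total variation at most $C_1$.

\smallskip
\textbf{Zooming in.} By Fubini's theorem, some deterministic $z_0\in\S^1$ is a.s.\ a Lebesgue point of $\kj_\infty$. Call $j_0$ the density there, and let $\phi_r(z)=\frac{z+rz_0}{1+r\bar z_0z}$. Let $B^r\d\theta$ be the pullback of $B\d\theta$ by $\phi_r^{-1}$, and put $\kj^r(B):=\kj(B^r)$. Since $|B^r|$ is dominated by a multiple of the Poisson kernel at $rz_0$, we have $\kj_\infty(B^r)\to\langle j_0,\int B\rangle$ as $r\to1$.

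Choose $r\to1$ and $R\to\infty$ diagonally so that, under $\mathbb P_R$, the restriction of $\kj^r$ to trigonometric polynomials converges in law to $\langle j_0,\int\cdot\,\rangle$. We take $R$ so large that the error terms for $\chi\circ\phi_r^{-1}$, whose constants grow polynomially in $1/(1-r)$, tend to zero in probability. Put $\gamma^r:=\gamma\circ\phi_r$. For polynomial $\chi$ and $F\geq0$, formula \eqref{eq:Girsanov} for $\chi\circ\phi_r^{-1}$ gives
\[\E_{\mathbb P_R}\big[F(\gamma^r\cdot\chi,\kj^r\circ\Ad_\chi+o(1))|\sigma_\chi(\gamma^r)|^2e^{-\kj^r(\chi'\chi^{-1})+o(1)}\big]\leq\E_{\mathbb P_R}[F(\gamma^r,\kj^r)].\]
With $F=1$, we see that each $\sigma_\chi(\gamma^r)$ is tight. The $\sigma_\chi$ span the matrix coefficients of $\cH_0$, so $\gamma^r$ is tight in $\cX$ by \eqref{eq:coords}. By Fatou's lemma, a subsequential limit $(\gamma,\kj)$ satisfies the same inequality without error terms, first for continuous $F$ and hence for Borel $F$.

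In the limit, $\kj$ has constant density $j_0$. Take for $F$ the indicator that the density is not constant. We find that $\Ad_{\chi^{-1}}j_0$ is a constant loop a.s.\ on $\{\sigma_\chi\neq0\}$. Apply this to $\chi=e^{tX}$, with $X$ elementary in either factor and $t\to0$ along the rationals. We get $[X,j_0]=0$, so $j_0=0$. Thus the law $\mu$ of $\gamma$ satisfies \eqref{eq:unitarising} with $\leq$ in place of equality.

\smallskip
\textbf{Conclusion.} This inequality implies equality. Indeed, using it for both $\chi$ and $\chi^{-1}$ gives
\[\int F(\gamma\cdot\chi)|\sigma_\chi|^2\d\mu=\int_{\{\sigma_{\chi^{-1}}\neq0\}}F\d\mu,\]
so that $\|\sigma_\chi\|^2_{L^2}=\mu(\sigma_{\chi^{-1}}\neq0)$. Let $\chi$ vary in a finite product of groups $K_\beta$. The left-hand side is continuous, as $\sigma_\chi$ stays in a finite dimensional subspace of $L^2(\mu)$. The right-hand side equals $1$ for almost every $\chi$, by real analyticity and Fubini's theorem. So it always equals $1$, and $\mu$ is unitarising.

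The convex set of unitarising measures is tight by Lemma \ref{lem:Schur} and \eqref{eq:coords}, and closed by the previous paragraph. Hence it has an extreme point. An extreme point is ergodic, since conditioning on an invariant event preserves \eqref{eq:unitarising}.
\end{proof}

\subsection{Root subgroup coordinates}\label{subsec:roots}
From now on, $\mu$ is any unitarising measure. Let $\cN^+$ be the group of $G_\C$-valued power series in $z$ with constant term in $N$, and $\cN^-:=(\cN^+)^*$. By $G$-invariance, almost every $\gamma$ factorises uniquely as
\[\gamma=n_-an_+,\qquad n_\pm\in\cN^\pm,\quad a\in T_\C.\]
Then $a^\lambda=\psi_{x,x}$, where $x$ is a unit highest weight vector of $\cH_\lambda$.

Fix a regular dominant $\xi$ in the coroot lattice. The inversion sets of the translations by $\pm n\xi$ in the affine Weyl group are
\[\{\alpha+m\delta|\,\alpha>0,\ 0\leq m<n\alpha(\xi)\},\qquad\{-\alpha+m\delta|\,\alpha>0,\ 1\leq m\leq n\alpha(\xi)\}.\]
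Each has $n\ell$ elements, where $\ell=2\rho(\xi)$. By repeating reduced words for $n=1$, we get sequences $(\beta_j)$ and $(\beta_j')$ whose first $n\ell$ terms enumerate these two sets. Here $\{\beta_1,\dots,\beta_j\}$ is the inversion set of an element $\mathsf w_j$, the root $\mathsf w_{j-1}^{-1}\beta_j$ is simple, and $\Ad_{z^\xi}e_{\beta_j}=e_{\beta_{j+\ell}}$. The elements $\mathsf w'_j$ are defined in the same way from $(\beta'_j)$. We may take for $\beta_1$ any simple root of $G$, while $\beta_1'=\delta-\vartheta$.

Put $U_j:=\mathsf w_j\cN^-\mathsf w_j^{-1}$ and $U'_j:=\mathsf w'_j\cN^+\mathsf w_j'^{-1}$. Then
\[U_j=(U_j\cap\cN^-)N_j,\qquad U'_j=N'_j(U'_j\cap\cN^+),\]
where $N_j$ and $N'_j$ are the unipotent groups with roots $\beta_1,\dots,\beta_j$ and $-\beta'_1,\dots,-\beta'_j$. \emph{Both consist of $N$-valued polynomial loops.} It follows that
\[\Sigma_{j,j'}:=(U_j\cap\cN^-)T_\C(U'_{j'}\cap\cN^+)=U_jT_\C U'_{j'},\]
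and the orbits of $U_j\times U'_{j'}$ in $\Sigma_{j,j'}$ are the level sets of $a$. This is a submanifold of codimension $j+j'$. In all the maps below, each coordinate depends smoothly on finitely many coordinates, so normal spaces have their usual meaning.

For $\eta\in\C$, let
\begin{equation}\label{eq:r}
\br_\beta(\eta):=e^{\eta f_\beta}(1+|\eta|^2)^{-\beta^\vee/2}e^{-\bar\eta e_\beta}\in K_\beta.
\end{equation}
For $\beta=\beta_j$, the last two factors preserve $\Sigma_{j,j'}$. Hence $(\eta,\gamma)\mapsto\br_{\beta_j}(\eta)\gamma$ is a bijection from $\C\times\Sigma_{j,j'}$ to $\Sigma_{j-1,j'}$. Arguing likewise on the right, we can write uniquely
\begin{equation}\label{eq:peel}
\gamma=\br(\eta)\,\gamma_{j,j'}\,\br'(\zeta),\qquad\gamma_{j,j'}\in\Sigma_{j,j'},
\end{equation}
with $\br(\eta)=\br_{\beta_1}(\eta_1)\cdots\br_{\beta_j}(\eta_j)$ and $\br'(\zeta)=\br_{\beta'_{j'}}(\zeta_{j'})\cdots\br_{\beta'_1}(\zeta_1)$. The coordinates $\eta_i,\zeta_i$ do not depend on $(j,j')$. We will use Lu's theorem \cite{Lu99,PP10}: $\br(\eta)\in\cN^-T_\C\,\nu(\eta)$, where $\nu$ is a diffeomorphism from $\C^j$ onto $N_j$. In the same way, $\br'(\zeta)\in\nu'(\zeta)T_\C\cN^+$ for a diffeomorphism $\nu'$ onto $N'_{j'}$.

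Let $\mu_{j,j'}$ be the law of $\gamma_{j,j'}$. We abbreviate the index $(n\ell,n'\ell)$ as $[n,n']$. For $\beta=\alpha+m\delta$, with $\alpha$ of either sign, put
\[s_\beta:=(k\Lambda_0+\hat\rho)(\beta^\vee)=\rho(\alpha^\vee)+\frac{2m(k+\check h)}{|\alpha|^2},\]
where $k\Lambda_0$ is the weight of $v$ and $\hat\rho$ is the affine Weyl vector. We write $a^\xi$ for the character of weight $\tr(\xi\,\cdot)$.

\begin{proposition}\label{prop:peel}
The variables $\eta_1,\dots,\eta_j,\zeta_1,\dots,\zeta_{j'},\gamma_{j,j'}$ are independent, and the coordinate attached to a root $\beta$ has density $\frac{s_\beta}\pi(1+|\cdot|^2)^{-1-s_\beta}$. Moreover, $\gamma\mapsto z^\xi\gamma z^{-\xi}$ is a bijection from $\Sigma_{[n,n]}$ to $\Sigma_{[n+1,n-1]}$ which preserves $a$, and it maps $C_n|a^\xi|^{2(k+\check h)}\mu_{[n,n]}$ to $\mu_{[n+1,n-1]}$ for some constant $C_n>0$.
\end{proposition}
\begin{proof}
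\textbf{Restriction to a stratum.} The vectors $f_{\beta_i}\gamma$, $i\leq j$, and $\gamma e_{\beta'_i}$, $i\leq j'$, form a frame of the normal bundle of $\Sigma_{j,j'}$. To first order, \eqref{eq:peel} has coordinates $(\eta,-\bar\zeta)$ in this frame. The top exterior power of the frame is invariant under $U_j\times U'_{j'}$. Indeed, the subgroup $(U_j\cap\cN^-)\times(U'_{j'}\cap\cN^+)$ changes the frame by unipotent matrices and is transitive on each orbit, and the stabilisers are unipotent groups.

Suppose that the first assertion holds for two strata $\Sigma,\Sigma'$ of equal codimension, with laws $\mu_\Sigma,\mu_{\Sigma'}$, and that $\chi$ maps an open subset $O\subset\Sigma$ onto an open subset $O'\subset\Sigma'$. Let $\Jac_\chi$ be the determinant of the induced map of normal spaces. We claim that
\begin{equation}\label{eq:restrict}
\int_OF(\gamma\cdot\chi)|\sigma_\chi|^2|\Jac_\chi|^{-2}\d\mu_\Sigma=C\int_{O'}F\d\mu_{\Sigma'},
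\end{equation}
where $C$ is the ratio of the two densities of $(\eta,\zeta)$ at the origin. To see this, let $F\geq0$ be bounded and continuous, and let $\varphi\geq0$ be continuous with compact support. Apply \eqref{eq:unitarising} to $F\varphi((\eta,\zeta)/\epsilon)$, where $(\eta,\zeta)$ are the coordinates normal to $\Sigma'$. Rescale the normal coordinates by $\epsilon$ on both sides and let $\epsilon\to0$. Dominated convergence on the right and Fatou's lemma on the left give $\leq$ in \eqref{eq:restrict}. The same argument for $\chi^{-1}$ gives the reverse inequality.

\smallskip
\textbf{Induction.} Assume the first assertion for $(j-1,j')$, and let $K_\beta$, $\beta=\beta_j$, act on $\Sigma_{j-1,j'}$ from the left. We compute the density in \eqref{eq:restrict} for the multiplication by $\br_\beta(\eta)$ at a point of $\Sigma_{j,j'}$. Only the middle factor of \eqref{eq:r} contributes: the first lies in $U_{j-1}$, while the last lies in $U_j$ and acts trivially on the normal line of $\Sigma_{j,j'}$ in $\Sigma_{j-1,j'}$. Since $\sum_{i<j}\beta_i=\hat\rho-\mathsf w_{j-1}\hat\rho$ takes the value $\hat\rho(\beta^\vee)-1$ on $\beta^\vee$, we find
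\[|\sigma_\chi|^2|\Jac_\chi|^{-2}=(1+|\eta|^2)^{-k\Lambda_0(\beta^\vee)}(1+|\eta|^2)^{1-\hat\rho(\beta^\vee)}=(1+|\eta|^2)^{1-s_\beta}.\]
By the cocycle property, $(1+|\eta_j|^2)^{s_\beta-1}\mu_{j-1,j'}$ is $K_\beta$-invariant wherever the action is defined. For almost every element of $K_\beta$, the exceptional sets are null by Fubini's theorem, so we may average over $K_\beta$. A Haar distributed element has the form $\br_\beta(\eta)t$, with $t\in T$ independent of $\eta$, and $\eta$ of density $\frac1\pi(1+|\eta|^2)^{-2}$. Hence $\eta_j$ is independent of $\gamma_{j,j'}$ and has the stated law. The step in $j'$ is symmetric.

\smallskip
\textbf{Translation.} Conjugation by $z^\xi$ fixes $T_\C$, and it maps $U_{n\ell}$ to $U_{(n+1)\ell}$ and $U'_{n\ell}$ to $U'_{(n-1)\ell}$. So it is a bijection between the two strata, and the density in \eqref{eq:restrict} may be computed at $\gamma=a$. There, $|\sigma_\chi|=|a^\xi|^k$, since $z^{-\xi}v$ has weight $k\,\tr(\xi\,\cdot)$. For each $\alpha>0$, exactly $\alpha(\xi)$ frame vectors $ae_{\beta'}$ are mapped to vectors $af_\beta=a^{-\alpha}f_\beta a$, and the other frame vectors are mapped to frame vectors. As $\sum_{\alpha>0}\alpha(\xi)\alpha=\check h\,\tr(\xi\,\cdot)$, we get $|\Jac_\chi|=|a^\xi|^{-\check h}$.
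\end{proof}

\begin{lemma}\label{lem:diag}
The density $C_n|a^\xi|^{2(k+\check h)}$ tends to $1$ in $L^1(\mu_{[n,n]})$ as $n\to\infty$. Moreover, $a^\lambda\in L^2(\mu)$ for all $\lambda\in P_k$, so that Lemma \ref{lem:Schur} applies to all these weights.
\end{lemma}
\begin{proof}
Let $|a|$ be the positive part of $a\in T_\C$. By \eqref{eq:r},
\[\log|a(\gamma)|=\log|a(\gamma_{[n,n']})|-\frac12\sum_\beta\mathsf e_\beta\,\alpha^\vee,\]
where $\beta=\alpha+m\delta$ runs over the roots used in \eqref{eq:peel}. The $\mathsf e_\beta$ are the variables $\log(1+|\eta_i|^2)$ and $\log(1+|\zeta_i|^2)$, so they are independent and exponential with rates $s_\beta$. The centred series converges in $L^2$. Its law does not depend on $\xi$, and its characteristic function has no zero. The sum of the means converges as $n\to\infty$ with $|n-n'|\leq2$, as one sees by pairing $\alpha+m\delta$ with $-\alpha+(m+1)\delta$. Hence $\log|a(\gamma_{[n,n']})|$ converges in probability to a variable $Z$ independent of $\eta$ and $\zeta$. Up to translation, the law of $Z$ does not depend on $\xi$.

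Now test the last assertion of Proposition \ref{prop:peel} against compactly supported functions of $|a|$. It shows that $C_n\to C\in(0,\infty)$, and that the law of $Z$ is unchanged by the weight $Ce^{2(k+\check h)\tr(\xi Z)}$. So this weight equals $1$ a.s., and the first claim follows from Scheff\'e's lemma. Since $\xi$ is arbitrary, $Z$ is deterministic. By Fatou's lemma,
\[\int|a^\lambda|^2\d\mu\leq e^{2\lambda(Z)}\liminf_{n\to\infty}\prod_\beta\frac{s_\beta}{s_\beta+\lambda(\alpha^\vee)}.\]
The denominators are positive for $\lambda\in P_k$, and each pair of factors contributes $1+O(m^{-2})$.
\end{proof}

\subsection{The tail}
We now show that conjugating $\gamma_{[n,n]}$ by $T$ has asymptotically no effect on $\gamma$. The first step is a bound near the circle. Let $x$ be a lowest weight vector of $V_\rho$, and put $M(g):=\max_{b\in\kB}|\langle bgx,x\rangle/\langle gx,x\rangle|$ for $g\in G_\C$.

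\begin{lemma}\label{lem:Hardy}
The variables $I_r:=\int_0^{2\pi}M(g_+(re^{i\theta}))\d\theta$, $\frac12\leq r<1$, are tight under $\mu$.
\end{lemma}
\begin{proof}
For $e\in\kg_\C$ nilpotent, $P(y)=\langle e^{ye}gx,x\rangle$ is a polynomial of bounded degree, and $\int_{|y|<1}|P'/P|\leq2\pi\deg P$ if $P\neq0$. Nilpotent elements span $\kg_\C$. So, by invariance of Haar measure, $\int_OM(hg)\d h$ is bounded uniformly in $g\in G_\C$ for each compact $O\subset G_\C$.

Choose elementary $X_i=e_iz-e_i^*z^{-1}$ such that $(e_i)$ is a real basis of $\kg_\C$, and let $\chi_t=\prod_ie^{t_iX_i}$. For fixed $\gamma$ and small $t$, left multiplication by $\chi_t$ changes $g_+$ into $h_tg_+$. Here $h_t$ is a polynomial loop of bounded degree, smooth in $t$, with $\del_{t_i}h_t(z)|_{t=0}=z\Ad_{g_0^{-1}}e_i$. Thus $t\mapsto h_t(z)$ is a diffeomorphism near $0$, uniformly for $\frac12\leq|z|\leq1$. This gives $\epsilon(\gamma)>0$ such that
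\[\sup_r\int_{|t|<\epsilon(\gamma)}I_r(\chi_t\gamma)\d t<\infty.\]
By \eqref{eq:unitarising}, the law of $\chi_t\gamma$ tends to $\mu$ in total variation as $t\to0$. Take $t$ uniform in a ball of small deterministic radius $\epsilon$. On the event $\{\epsilon(\gamma)>\epsilon\}$, the family $I_r(\chi_t\gamma)$ is tight by Markov's inequality. Letting $\epsilon\to0$ concludes the proof.
\end{proof}

Let $N^{(d)}\subset N$ be the subgroup with roots of height at least $d$. We write $\gamma\sim_d\tilde\gamma$ if
\[\gamma=n_-an_+,\qquad\tilde\gamma=n_-\nu_-a\nu_+n_+,\]
where $\nu_\pm\in\cN^\pm$ take values in $N^{(d)}$. Let $\cG_d$ be the $\sigma$-algebra generated by the equivalence class of $\gamma$.

\begin{proposition}\label{prop:determined}
Up to null sets, $\cG_1$ is the whole Borel $\sigma$-algebra.
\end{proposition}
\begin{proof}
Let $\gamma,\tilde\gamma$ be two samples of $\mu$ which have the same class for $\sim_d$ and are conditionally independent given this class. It suffices to show that $\gamma\sim_{d+1}\tilde\gamma$ a.s., since then $\cG_d=\cG_{d+1}$ for all $d$. For a root $\alpha$ of height $d$, let $D=\sum_{m\in\Z}D_mz^m$ be the $e_\alpha$-component of $\log\nu_-+\Ad_a\log\nu_+$. We must prove that $D=0$. We will show that $(D_m)$ is stationary and tends to zero.

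\smallskip
\textbf{Stationarity.} Conjugation by $N$ is trivial on $N^{(d)}/N^{(d+1)}$, and the groups $N_j,N'_{j'}$ are $N$-valued. So the action of $U_j\times U'_{j'}$ on $\Sigma_{j,j'}$ preserves both $\sim_d$ and $D$, and so does right multiplication by $T_\C$. Left multiplication by $t\in T_\C$ and conjugation by $z^\xi$ on $\Sigma_{[n,n]}$ preserve $\sim_d$, and they multiply $D$ by $t^\alpha$ and $z^{\alpha(\xi)}$ respectively.

In view of \eqref{eq:r}, the loops $\gamma$ and $\tilde\gamma$ therefore have the same coordinates $\eta,\zeta$. By Proposition \ref{prop:peel}, the pair $(\gamma_{[n,n']},\tilde\gamma_{[n,n']})$ is independent of the coordinates which have been removed, and it is built from $\mu_{[n,n']}$ as $(\gamma,\tilde\gamma)$ is built from $\mu$. Its series $D_{[n,n']}$ satisfies
\[D=d_nD_{[n,n']},\qquad d_n:=\prod_{j\leq n\ell}(1+|\eta_j|^2)^{-\alpha(\beta_j^\vee)/2}.\]
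The function $a$ is $\cG_d$-measurable. By Proposition \ref{prop:peel} and Lemma \ref{lem:diag}, the total variation distance between the laws of $z^{\alpha(\xi)}D_{[n,n]}$ and $D_{[n+1,n-1]}$ thus tends to zero. Both are independent of $d_n$, so the same is true of the laws of $z^{\alpha(\xi)}D$ and $(d_n/d_{n+1})D$. As $d_n/d_{n+1}\to1$ in probability, the law of $(D_m)$ is invariant under the shift by $\alpha(\xi)>0$.

\smallskip
\textbf{Decay.} Let $D_+(z)=\sum_{m\geq0}D_mz^m$ and $R(g)=\langle f_\alpha gx,x\rangle/\langle gx,x\rangle$. For $\nu\in N^{(d)}$, the difference $R(\nu g)-R(g)$ is $\|e_\alpha x\|^2/\|x\|^2\neq0$ times the $e_\alpha$-component of $\log\nu$. So $D_+$ is a constant multiple of $a^\alpha(R(\tilde n_+)-R(n_+))$. Since $n_+\in Ng_+$, it is meromorphic in $\D$, and
\[|D_+(z)|\leq C(\gamma,\tilde\gamma)\big(M(g_+(z))+M(\tilde g_+(z))\big).\]
If $D_+$ had poles in $\D$, the partial fractions at those closest to the origin would give $\max_{0\leq i<q}|D_{m+i}|\to\infty$ for some $q$. Stationarity rules this out. So $D_+$ is holomorphic, and $\int|D_+(re^{i\theta})|\d\theta$ increases with $r$. By Lemma \ref{lem:Hardy} this integral is tight, hence a.s.\ bounded. Thus $D_+$ belongs to the Hardy space of exponent $1$, and $D_m\to0$ as $m\to\infty$. By stationarity, $D=0$.
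\end{proof}

For $t\in T$, let $\cS_n^t$ be the map which replaces $\gamma_{[n,n]}$ by $t\gamma_{[n,n]}t^{-1}$ in \eqref{eq:peel}. It preserves $\mu$, by Proposition \ref{prop:peel} and the invariance of $\mu$ under conjugation by $T$.

\begin{proposition}\label{prop:tail}
For all $t\in T$ and $F\in L^2(\mu)$, we have $F\circ\cS_n^t\to F$ in $L^2(\mu)$.
\end{proposition}
\begin{proof}
Write $n_-=\bar\nu_-t_-\nu_-$ and $n_+=\nu_+t_+\bar\nu_+$, where $\bar\nu_\pm,t_\pm,\nu_\pm$ take values in $\bar N,T_\C,N$. By Proposition \ref{prop:determined}, the Borel $\sigma$-algebra is generated by $a$ and the Taylor coefficients of $\bar\nu_\pm$ and $t_\pm$. As $\cS_n^t$ preserves $\mu$, it suffices to prove convergence in probability for these functions. The function $a$ is unchanged, and by symmetry we only treat $\bar\nu_-$ and $t_-$. Right multiplication by $\br'(\zeta)$ in \eqref{eq:peel} does not affect them.

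We have $n_-(\gamma)\in n_-(\br(\eta))(U_j\cap\cN^-)$. For fixed $m$ and large $j$, the $\bar N$-valued elements of $U_j\cap\cN^-$ are trivial modulo $z^{-m}$. So each coefficient of $\bar\nu_-$ is a continuous function of finitely many $\eta_j$, and it is fixed by $\cS_n^t$ for large $n$.

Next, the ratio $\varphi:=t_-(\gamma)/t_-(\gamma_{[1,1]})$ is read from the Gauss decomposition of $\br(\eta_1,\dots,\eta_\ell)^{-1}\bar\nu_-$. Hence each of its coefficients is also a continuous function of finitely many $\eta_j$, and $\varphi(0)=1$. Conjugation by $z^{i\xi}$ maps $\Sigma_{[0,i]}$ onto $\Sigma_{[i,0]}$, preserves $t_-$, and shifts the indices of $\eta$ by $i\ell$. Therefore
\[t_-(\gamma)=t_-(\gamma_{[n,n]})\prod_{i=0}^{n-1}\varphi(\eta_{i\ell+1},\eta_{i\ell+2},\dots).\]
The map $\cS_n^t$ fixes $t_-(\gamma_{[n,n]})$ and $\eta_1,\dots,\eta_{n\ell}$, and only rotates the later $\eta_j$. Modulo $z^{-m}$, it thus changes a bounded number of factors at the end of the product. These tend to $1$ in probability, since $\eta_j\to0$ in probability.
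\end{proof}

\subsection{Test functions}\label{subsec:test}
We now assume $k>\check h$. After the change of variable $z\mapsto1/z$ in the left factor, $\Pi$ is a representation at level $k$ for the group $G\times G$. For $u\in\kg_\C[z,z^{-1}]$, let $V^L_u$ and $V^R_u$ be the complex linear extensions of the vector fields of left and right multiplication by $LG$. The currents are first order differential operators, obtained by differentiating \eqref{eq:Pi}. For $m\geq0$ they have no term of order zero: $J^L_{b,m}=-V^L_{bz^{-m}}$ and $J^R_{b,m}=V^R_{bz^m}$.

Let $\mathcal B$ be the Hilbert space of matrix-valued series $\sum c_nz^n$ with $\sum(1+n)^24^{-n}|c_n|^2<\infty$; multiplication is continuous on it. Almost surely, $g_+(z)$ and $g_-(1/z)$ belong to $\mathcal B$. Let $\cC_0$ consist of the smooth functions of $(g_-,g_0,g_+)$, for this norm, with bounded support and bounded derivatives of all orders. It is dense in $L^2(\mu)$. Let $\cC$ be the span of the spaces $\Pi(\chi)\cC_0$.

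\begin{proposition}\label{prop:test}
The space $\cC$ is a smooth domain on which \eqref{eq:number} holds.
\end{proposition}
\begin{proof}
We treat the left action; the right one is symmetric. Infinitesimal left multiplication by $u$ gives
\begin{equation}\label{eq:vf}
\dot g_-=g_-Y_{<0},\qquad\dot g_0=Y_0g_0,\qquad\dot g_+=\Ad_{g_0^{-1}}(Y_{>0})g_+,
\end{equation}
where $Y=\Ad_{g_-^{-1}}u$ and the subscripts select powers of $z$. This is a continuous polynomial vector field, and the terms of order zero are the coordinates \eqref{eq:coords}. So the currents preserve $\cC_0$. The flow exists for a short time uniformly on bounded sets, which gives differentiability in $L^2(\mu)$.

The field $V^L_{bz^{-m}}$ acts on holomorphic coordinates by \eqref{eq:vf} with $u=bz^{-m}$, which is exponentially small in $m$. It acts on antiholomorphic coordinates by the conjugate of \eqref{eq:vf} with $u=-bz^m$. Write $\Ad_{g_-g_0}=\sum_nZ_nz^{-n}$, and recall that $\Ad_{g^{-1}}$ is the transpose of $\Ad_g$. For $F\in\cC_0$, we obtain
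\[|V^L_{bz^{-m}}F|\leq C_F\sum_{n\geq0}(1+|m-n|)2^{-|m-n|}|Z_n|,\]
and hence $\sum_m\frac1m|V^L_{bz^{-m}}F|^2\leq C_F'\sum_n\frac{|Z_n|^2}{1+n}$.

Since $k\geq2$, we have $\vartheta\in P_k$. By Lemma \ref{lem:diag} and \eqref{eq:vertex} at $z=0$,
\[\sum_{n\geq0}|w|^{2n}\int|Z_n|^2\d\mu=C(1-|w|^2)^{-2\Delta_\vartheta}.\]
Thus $\int|Z_n|^2\d\mu=O(n^{2\Delta_\vartheta-1})$. As $2\Delta_\vartheta=\frac{2\check h}{k+\check h}<1$, this proves \eqref{eq:number} on $\cC_0$.

All these properties pass to $\cC$, because $\Ad_\chi$ shifts the modes by a bounded amount with bounded coefficients. The functions $\Pi(\chi)F$, $F\in\cC_0$, are still smooth: they vanish near $\{\sigma_\chi=0\}$, since $\sigma_{\chi^{-1}}$ is bounded on the support of $F$.
\end{proof}

\subsection{Completing the proof}
Existence is Proposition \ref{prop:existence}. Let $\mu$ be ergodic. By Lemmas \ref{lem:Schur} and \ref{lem:diag}, the map of Theorem \ref{thm:PW} is an equivariant isometry, and it remains to show that it is onto.

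By Propositions \ref{prop:hw} and \ref{prop:test}, $L^2(\mu)$ is generated by highest weight vectors in $\cQ$. Let $\Psi\neq0$ be one of them. This means that $V^L_u\Psi=0$ for polynomial $u$ in the Lie algebra of $\cN^-$, that $V_u^R\Psi=0$ for polynomial $u$ in the Lie algebra of $\cN^+$, and that
\[\Psi(t\gamma t')=t^\lambda t'^{\lambda'}\Psi(\gamma),\qquad t,t'\in T,\]
for some $\lambda,\lambda'\in P_k$. We must show that $\Psi$ is a multiple of $a^\lambda$.

Consider \eqref{eq:peel} with $j=j'=n\ell$. Give the space of the $\eta$ the complex structure pulled back by $\nu:\C^j\to N_j$. If $\bar Z$ is a vector field of type $(0,1)$ on this space, then $\bar Z\nu=0$, so $u:=(\bar Z\br)\br^{-1}$ is a polynomial loop in the Lie algebra of $\cN^-T_\C$. For $F\in\cC$, we have
\[\bar Z(a^{-\lambda}F)=a^{-\lambda}(V^L_u-\lambda(u))F,\]
where $\lambda$ is applied to the component of $u$ in the Lie algebra of $T_\C$. Let $F\to\Psi$ in $\cQ$. The conditional density of $\eta$ is smooth and positive. So, for almost every value of the other variables, $a^{-\lambda}\Psi$ solves the Cauchy--Riemann equations weakly, and it is an entire function on $N_j$.

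Let $T$ act on $L^2(\mu)$ by conjugating the factor $\br(\eta)$ only. This preserves $\mu$ and $a$, and it conjugates $\nu(\eta)$. The group $N_j$ is $N$-valued, so every non-constant monomial on it has weight in $Q_+\setminus\{0\}$. Hence all the weights of $\Psi$ for this action lie in $Q_+$, and its component of weight zero is $a^\lambda$ times a function independent of $\eta$. The same holds for the conjugation of $\br'(\zeta)$, with $\lambda'$ in place of $\lambda$ and \emph{with the same cone $Q_+$}, because $N'_j$ is also $N$-valued.

Let $\mathcal R_n^t$ conjugate both factors by $t$. Then $\mathcal R_n^t\circ\cS_n^t$ is the conjugation of $\gamma$ by $t$, so Proposition \ref{prop:tail} gives
\[\Psi\circ\mathcal R_n^t\longrightarrow t^{\lambda-\lambda'}\Psi\qquad\text{in }L^2(\mu).\]
Integrating over $T$, we see that the component of $\Psi$ of weight $\lambda-\lambda'$ for $\mathcal R_n$ converges to $\Psi$. Hence $\lambda-\lambda'\in Q_+$. The same argument applies to the function $\overline{\Psi(\gamma^*)}$ and the image of $\mu$ by $\gamma\mapsto\gamma^*$, and gives $\lambda'-\lambda\in Q_+$. Therefore $\lambda=\lambda'$.

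Two elements of $Q_+$ with zero sum both vanish. So $f:=a^{-\lambda}\Psi$ is a limit in probability of functions which depend on neither $\eta_1$ nor $\zeta_1$. Being $T\times T$-invariant, $f$ is then invariant under $K_{\beta_1}$ on the left and $K_{\beta_1'}$ on the right. The involution $\gamma\mapsto\gamma^*$ gives the same with the sides exchanged. Now $\beta_1$ can be any simple root of $G$ and $\beta'_1$ is the remaining affine simple root. Hence $f$ is invariant under $LG\times LG$, and it is constant by ergodicity. This proves Theorem \ref{thm:PW}.\qed

\section{Proof of Theorem \ref{thm:chaos}}

By \eqref{eq:vertex}, we have $\langle\Phi^\epsilon_\lambda(e^{i\theta})y,x\rangle=\psi_{x(z),y(z)}$ for $z=e^{-\epsilon+i\theta}$. Lemmas \ref{lem:Schur} and \ref{lem:diag} give, for $z,z'\in\D$,
\[\langle\psi_{x(z),y(z)},\psi_{x'(z'),y'(z')}\rangle=c_\lambda\langle y,y'\rangle\langle x',x\rangle|1-z\bar z'|^{-4\Delta_\lambda}.\]
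If $4\Delta_\lambda\geq1$, the mean of $\Phi_\lambda^\epsilon$ over the circle is therefore unbounded in $L^2(\mu)$. If $4\Delta_\lambda<1$, the kernel converges in $L^1(\S^1\times\S^1)$ as both radii tend to $1$. Then each Fourier coefficient of $\Phi^\epsilon_\lambda$ is Cauchy in $L^2(\mu)$, with a norm bounded uniformly in $\epsilon$ and in the frequency. This gives the convergence in $L^2(\mu;H^{-1}(\S^1))$ and the two-point function.

For the transformation rule, we may assume $\chi_2=1$ by symmetry. Write $\chi_1^{-1}g_-=\tilde g_-h$, where $h$ is a polynomial loop depending on $\gamma$. Replacing $\gamma$ by $\gamma\cdot\chi$ changes $g_-(1/\bar z)g_0g_+(z)$ into
\[\chi_1(1/\bar z)^{-1}g_-(1/\bar z)\,h(1/\bar z)^{-1}h(z)\,g_0g_+(z).\]
Since $|z-1/\bar z|=O(\epsilon)$, it follows that
\[\left|\Phi^\epsilon_\lambda(\gamma\cdot\chi)-\varrho_\lambda(\chi_1)^{-1}\Phi_\lambda^\epsilon(\gamma)\right|\leq C(\gamma)\epsilon^{1-2\Delta_\lambda}|\varrho_\lambda(g_-(1/\bar z)g_0)|\,|\varrho_\lambda(g_0g_+(z))|.\]
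By \eqref{eq:vertex}, each of the last two factors has second moment $O(\epsilon^{-2\Delta_\lambda})$. So the norm of the left-hand side in $L^1(\S^1)$ is $O(\epsilon^{1-4\Delta_\lambda})$ in probability, and the rule follows by letting $\epsilon\to0$.\qed

\end{document}
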